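\documentclass[a4paper,12pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{lemma}{{\sc Lemma}}[section]
\newtheorem{proposition}[lemma]{{\sc Proposition}}
\newtheorem{theorem}[lemma]{{\sc Theorem}}
\newtheorem{corollary}[lemma]{{\sc Corollary}}
\newtheorem{remark}[lemma]{{\sc Remark}}
\numberwithin{equation}{section}
\def\BC{{\mathbb C}}\def\BQ{{\mathbb Q}}\def\BZ{{\mathbb Z}}
\def\CB{{\mathcal B}}\def\CF{{\mathcal F}}\def\CI{{\mathcal I}}
\def\CN{{\mathcal N}}\def\CR{{\mathcal R}}
\def\pC{{}^p\!C}
\def\lrl{\leq_{LR}}
\def\sgn{{\rm sgn}}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\IC}{IC}
\DeclareMathOperator{\CCy}{CC}
\DeclareMathOperator{\pr}{pr}

\title[$p$-canonical basis and the geometric filtration]
{The $p$-canonical basis and the geometric filtration of an affine Hecke algebra}
\author{Claude}
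\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
The affine Hecke algebra of a complex reductive group $G$ is the equivariant
$K$-group of the Steinberg variety, so it is filtered by the closed $G$-stable
subsets of the nilpotent variety. We show that this filtration is compatible
with the $p$-canonical basis, for $G$ of any type and any good prime $p$. We
also show that for such $p$ the two-sided $p$-cells of a finite Weyl group are
its Kazhdan-Lusztig cells. As a consequence, Humphreys' conjecture on support
varieties of tilting modules holds for all $p$ greater than the Coxeter number.
\end{abstract}
\maketitle
\setcounter{section}{-1}

\section{Introduction}

Let $G$ be a connected reductive group over $\BC$ whose derived group is simply
connected, $\CN$ its nilpotent variety and $\tilde W_a$ its extended affine Weyl
group. Kazhdan-Lusztig \cite{KL2} and Ginzburg \cite{G} found an isomorphism
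\[
\Phi:H(\tilde W_a)\to K^{G\times\BC^*}(Z)
\]
from the Hecke algebra to the equivariant $K$-group of the Steinberg variety. The
classes supported over a closed $G$-stable subset $V$ of $\CN$ form a two-sided
ideal $K_V$. Lusztig \cite{L4} attached a nilpotent orbit $O_w$ to each
$w\in\tilde W_a$, and it was conjectured that $K_V$ is spanned by the images of
the Kazhdan-Lusztig basis elements $C_w$ with $O_w\subset V$. Tanisaki and Xi
\cite{TX} proved this in type $A$, and Xi \cite{X} proved it in all types after
tensoring with $\BQ$. Bezrukavnikov's theorem \cite[Theorem 55]{B} completes the
proof; see \cite[\S1.2]{BKK}.

In modular representation theory the place of $\{C_w\}$ is taken by the
$p$-canonical basis $\{\pC_w\}$ (\cite{JMW,JW}), of which $\{C_w\}$ is the case
$p=0$. It is natural to ask whether $K_V$ is also spanned by a part of this
basis. The finite generation argument of Achar, Hardesty and Riche \cite{AHR}
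gives this when $p$ exceeds a bound which is not explicit. In type $A$ it can
be deduced for all $p$ from \cite[Theorem 4.3]{TX}; compare \cite{Ha}. This
compatibility of $p$-cells with Kazhdan-Lusztig cells is the point at which the
approach to Humphreys' conjecture surveyed in \cite{AR2} needs $p$ to be large.

We prove that, for every $G$ and every prime $p$ which is good for $G$,
\[
\{\Phi(\pC_w)\mid O_w\subset V\}\ \text{ is a basis of }K_V
\]
(Theorem \ref{thm:main}). The hypothesis on $p$ cannot be dropped (Remark
\ref{rem:bad}). Humphreys' conjecture for $p$ greater than the Coxeter number
follows (Corollary \ref{cor:H}).

There are two key results. The first says that in a finite Weyl group the
two-sided $p$-cells, with their partial order, are the Kazhdan-Lusztig cells if
$p$ is good (Theorem \ref{thm:finite}). Jensen \cite{J} determined the $p$-cells
in type $A$, and showed that in types $B$ and $C$ the Kazhdan-Lusztig cells are
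unions of $p$-cells for $p>2$. Miemietz, Roth and Tubbenhauer \cite{MRT} recently
treated the subregular and submaximal cells. The second does not involve $p$. It
says that each simple module of the affine Hecke algebra is detected by a finite
parabolic subgroup inside its own two-sided cell (Theorem \ref{thm:key}). For the
modules attached to the trivial semisimple element and the trivial local system
this is due to Lusztig \cite{L4,L9}. Closely related statements underlie the
wavefront set computations of \cite{CMO}, for real infinitesimal character, and
of \cite{W}, for $SO(2n+1)$.

Section \ref{sec:Hecke} fixes notation. Finite Weyl groups are treated in
Section \ref{sec:finite}. In Section \ref{sec:affine} we state the main theorem
and reduce it to Theorem \ref{thm:key}, which is proved in Section
\ref{sec:classical} for classical groups and in Section \ref{sec:exc} for
exceptional groups. Appendices \ref{app:trace} and \ref{app:cusp} contain two
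results needed in Section \ref{sec:finite}, on traces of Soergel bimodules and on
cuspidal families.

\section{Hecke algebras}\label{sec:Hecke}

Let $(W,S)$ be a finite or affine Weyl group with a fixed Cartan matrix. Let
$\Omega$ be a group acting by automorphisms of this matrix, and put
$\tilde W=\Omega\ltimes W$. The Hecke algebra $H=H(\tilde W)$ over
$\BZ[v^{\pm1}]$, $q=v^2$, has the basis $\{T_w\}$ with $(T_s+1)(T_s-q)=0$ for
$s\in S$. We normalize the Kazhdan-Lusztig basis \cite{KL1} by
$C_w=v^{-\ell(w)}\sum_yP_{y,w}(q)T_y$. The preorder $\lrl$ is the one for which
$1$ is maximal. For a two-sided cell $c$, the ideals $H_{\le c}$ and $H_{<c}$ are
spanned by the $C_w$ in the cells $c'\le c$ and $c'<c$ respectively. We write $a$
for Lusztig's $a$-function. If $I\subset S$ generates a finite group $W_I$, its
longest element $w_I$ is called a parabolic element.

For $w\in W$ let $\pC_w$ be the character of the indecomposable parity sheaf
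indexed by $w$, with coefficients of characteristic $p$. Put
$\pC_{\omega w}=T_\omega\,\pC_w$ for $\omega\in\Omega$. We use the following
facts from \cite{JMW,JW}. We have
\begin{equation}\label{eq:pos}
\pC_w=\sum_{y\le w}m_{y,w}C_y,\qquad m_{w,w}=1,\quad
m_{y,w}\in\BZ_{\ge0}[v^{\pm1}].
\end{equation}
If $m_{y,w}\ne0$, the descent sets of $y$ contain those of $w$. In particular
$\pC_{w_I}=C_{w_I}$. The structure constants of both bases lie in
$\BZ_{\ge0}[v^{\pm1}]$. Both bases are compatible with standard parabolic
subgroups and with direct products.

A two-sided ideal is called a \emph{cell ideal} if it is spanned by some of the
$C_w$, and a \emph{$p$-ideal} if it is spanned by some of the $\pC_w$. Such an
ideal is a direct summand of the $\BZ[v^{\pm1}]$-module $H$. It is therefore
determined by its span over any field containing $\BZ[v^{\pm1}]$.

\begin{lemma}\label{lem:p}
Let $\CI$ be a cell ideal and let $\CI^p$ be the span of the $\pC_w$ which lie in
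$\CI$. Then $\CI^p$ is a $p$-ideal. If $\CI^p=\CI$, then $\pC_w\in\CI$ if and
only if $C_w\in\CI$.
\end{lemma}
\begin{proof}
If $\pC_w\in\CI$, then $\pC_x\,\pC_w\,\pC_{x'}$ lies in $\CI$ and is a nonnegative
combination of elements $\pC_z$. By \eqref{eq:pos} there is no cancellation, so
each of these lies in $\CI$. The second assertion follows from the
unitriangularity in \eqref{eq:pos}.
\end{proof}

\section{Finite Weyl groups}\label{sec:finite}

In this section $\tilde W=W$ is finite with longest element $w_0$, and $p$ is
good for its root system.

\begin{theorem}\label{thm:finite}
The $p$-ideals of $H(W)$ are the cell ideals. Equivalently, the two-sided
preorders on $W$ defined by $\{\pC_w\}$ and by $\{C_w\}$ coincide.
\end{theorem}

We identify the simple modules of the split semisimple algebra $\BQ(v)\otimes H$
with $\Irr W$ through the specialization
\begin{equation}\label{eq:spec}
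h\mapsto\bar h:\qquad v\mapsto1,\quad T_w\mapsto\sgn(w)w.
\end{equation}
For an ideal $\CI$ let $\Sigma(\CI)$ be the set of $E\in\Irr W$ on which $\CI$
acts nontrivially. It determines $\BQ(v)\otimes\CI$. We recall the following from
\cite[Chapters 4, 5]{L84}.
\begin{itemize}
\item[(a)] Each $E$ belongs to a two-sided cell $c(E)$, and
$E\in\Sigma(H_{\le c})$ if and only if $c(E)\le c$. The sets
$\CF_c=\{E\mid c(E)=c\}$ are the families, and $a(E)=a(c(E))$.
\item[(b)] We have $c(E\otimes\sgn)=c(E)w_0$, and $c\mapsto cw_0$ reverses the
order.
\item[(c)] Let $E'\in\Irr W_I$ occur in $E$, and let $c$ be the cell of $W$
containing $c(E')$. Then $c(E)\le c$. Equality holds if and only if $E$ occurs in
the truncated induction $J(E')$.
\end{itemize}

\begin{lemma}\label{lem:par}
Let $\CI$ be a $p$-ideal, $\Sigma=\Sigma(\CI)$ and $I\subset S$. Each of the sets
\begin{align*}
\Sigma_\forall&=\{E'\in\Irr W_I\mid\text{every $E$ containing $E'$ lies in }\Sigma\},\\
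\Sigma_\exists&=\{E'\in\Irr W_I\mid\text{some $E$ containing $E'$ lies in }\Sigma\}
\end{align*}
is of the form $\Sigma(\CI')$ for a $p$-ideal $\CI'$ of $H(W_I)$.
\end{lemma}
\begin{proof}
For $\Sigma_\forall$ take $\CI'=\CI\cap H(W_I)$.

Let $\pr:H\to H(W_I)$ be the projection which kills $T_w$ for $w\notin W_I$. It
is $H(W_I)$-bilinear, and it is adjoint to the inclusion for the standard
symmetrizing traces. So, over $\BQ(v)$, the orthogonal of the ideal $\pr(\CI)$ is
the intersection of $H(W_I)$ with the sum of the blocks outside $\Sigma$. This
gives $\Sigma(\pr(\CI))=\Sigma_\exists$.

Put $u=w_Iw_0$. The ideal $\pr(\CI)$ is also the image of $\CI$ under
$h\mapsto v^{-\ell(u)}\pr(hT_{u^{-1}})$. This map extracts the coefficients of
$h$ on the coset $W_Iu$. The Schubert cells indexed by $W_Iu$ form an open set,
which is an affine space bundle over the flag variety of the Levi subgroup. The
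restriction of an indecomposable parity sheaf to this open set is indecomposable
or zero (\cite[Proposition 2.11]{JMW}). Hence the map sends $\pC_{xu}$ to $\pC_x$
for $x\in W_I$ and kills the other $\pC_w$. Thus $\pr(\CI)$ is a $p$-ideal.
\end{proof}

The next lemma uses the relation between decomposition numbers and
characteristic cycles found by Vilonen and Williamson \cite{VW}.

\begin{lemma}\label{lem:cc}
For each two-sided cell $c$ there is $w\in W$ with
$\pC_w\in H_{\le c}\setminus H_{<c}$.
\end{lemma}
\begin{proof}
Let $k$ be a field of characteristic $p$. Consider the simple perverse sheaves
$\IC_y(\BC)$ and $\IC_z(k)$ on the flag variety of the Langlands dual group. By
Achar-Riche \cite[\S2.5]{AR}, the multiplicity of $\IC_z(k)$ in the costandard
sheaf $\nabla_x$ is the coefficient of $T_{xw_0}$ in $\pC_{zw_0}$ at $v=1$. The
same formula holds over $\BC$ with $C_{zw_0}$. The characteristic cycle of a
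complex depends only on its local Euler characteristics, so the two formulas give
\begin{equation}\label{eq:cc}
\CCy(\IC_y(\BC))=\sum_zm_{yw_0,zw_0}(1)\,\CCy(\IC_z(k)).
\end{equation}
All the cycles here are effective, because the sheaves are perverse (see
\cite{VW}).

The image of the support of $\CCy(\IC_y(\BC))$ under the moment map sweeps out
the closure of a special nilpotent orbit $o_y$ (\cite{BB}). We have
$o_y\subset\overline{o_{y'}}$ if and only if $y\lrl y'$ (\cite{BV,Ge}). Fix
$y_0\in cw_0$ and a component $\Lambda$ of $\CCy(\IC_{y_0}(\BC))$ whose image
meets $o_{y_0}$. By \eqref{eq:cc} there is $z$ such that
$m_{y_0w_0,zw_0}\ne0$ and $\Lambda$ occurs in $\CCy(\IC_z(k))$. If
$m_{yw_0,zw_0}\ne0$, then $\Lambda$ occurs in $\CCy(\IC_y(\BC))$. Hence
$y_0\lrl y$, that is, $yw_0\lrl y_0w_0$. So $w=zw_0$ has the required property.
\end{proof}

\begin{lemma}\label{lem:wI}
Assume that $W$ is irreducible and not of type $A$. Let $\CI$ be a $p$-ideal with
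$H_{<c}\subsetneq\CI\subset H_{\le c}$. Then $C_{w_I}\in\CI$ for every parabolic
element $w_I\in c$.
\end{lemma}
\begin{proof}
Let $M$ be the set of $y\in W$ which are maximal in $W_IyW_I$. The $C_y$ and the
$\pC_y$ with $y\in M$ span the same submodule $H_M$. Let $\mu_I$ be the product
of the positive roots of $W_I$. For $h\in H_M$ the polynomial $\bar h\mu_I$ is
$W_I$-anti-invariant of degree $\ell(w_I)$. Hence
\begin{equation}\label{eq:d}
\bar h\,\mu_I=|W_I|\,d(h)\,\mu_I
\end{equation}
for a rational number $d(h)$. By Proposition \ref{prop:trace} it suffices to find
$h\in\CI\cap H_M$ such that $d(h)$ is an integer prime to $p$.

The $W$-module generated by $\mu_I$ is the special representation $E_c$ in
$\CF_c$. We have $M\cap c=\Gamma\cap\Gamma^{-1}$, where $\Gamma$ is the left cell
of $w_I$. Write $C_{w_I}^2=\pi C_{w_I}$. For $x,y\in M\cap c$ the product
$C_xC_y$ is divisible by $\pi$, which is bar-invariant of degree $a(c)$ in $v$.
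So, as in \cite[\S4]{TX}, the elements $\pi^{-1}C_y$ $(y\in M\cap c)$ multiply
modulo $H_{<c}$ like the basis elements $t_y$ of the asymptotic ring. They span
the corner algebra of $\BQ(v)\otimes H_{\le c}/H_{<c}$ defined by the idempotent
$\pi^{-1}C_{w_I}$. They act on the line $C_{w_I}E_c$ by the scalars
$n_y={\rm tr}(t_y,E_c)$, so $d(C_y)=n_y$. By \cite[\S3]{L87} the $n_y$ are
positive integers, $n_{y^{-1}}=n_y$, and $\sum n_y^2=f_{E_c}$. The last number is
the order of the finite group attached to $\CF_c$, and is prime to $p$.

We claim that $E_c\in\Sigma(\CI)$. Some $\pC_w\in\CI$ involves a $C_x$ with
$x\in c$. For suitable $x',x''$ the element
$C_{w_I}C_{x'}\,\pC_w\,C_{x''}C_{w_I}$ of $\CI\cap H_M$ is then a nonnegative
combination of the $C_y$ which involves $C_{w_I}$. Since $n_y>0$, it acts
nontrivially on $E_c$.

Now put $h=\sum_{y\in M\cap c}n_yC_y$. Modulo $H_{<c}$ it is a multiple of the
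central idempotent of the corner algebra belonging to the character $(n_y)$. So
it kills all members of $\CF_c$ other than $E_c$. Hence
$h\in H\cap(\BQ(v)\otimes\CI)=\CI$, and $d(h)=f_{E_c}$.
\end{proof}

We now prove Theorem \ref{thm:finite} by induction on $|S|$. We may assume that
$W$ is irreducible. The main point is the following assertion.
\begin{equation}\label{eq:claim}
\text{If $\CI$ is a $p$-ideal and $H_{<c}\subsetneq\CI\subset H_{\le c}$, then
$\CI=H_{\le c}$.}
\end{equation}
The set $\Sigma=\Sigma(\CI)$ consists of the families below $c$ and a nonempty
part of $\CF_c$. We must show that $\CF_c\subset\Sigma$. For $I\ne S$ the sets
$\Sigma_\forall$ and $\Sigma_\exists$ are unions of families, by Lemma
\ref{lem:par} and the induction hypothesis. We follow Lusztig's division of
families into three kinds (\cite[8.1]{L84}).

Suppose that $J$ maps a family $\CF'$ of some $W_I\ne W$ bijectively onto
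$\CF_c$. By (c), an element $E'\in\CF'$ lies in $\Sigma_\forall$ if and only if
$J(E')\in\Sigma$. This holds for one $E'$, hence for all of them.

Suppose that $J$ maps $\CF'$ bijectively onto $\CF_c\otimes\sgn$. By (b) and (c),
any $E$ containing $E'\otimes\sgn$ with $E'\in\CF'$ satisfies $c(E)\ge c$, with
equality only for $E=J(E')\otimes\sgn$. So $E'\otimes\sgn$ lies in
$\Sigma_\exists$ if and only if $J(E')\otimes\sgn\in\Sigma$. Again this holds for
one $E'$, hence for all of them.

Otherwise $\CF_c$ is cuspidal, and $W$ is not of type $A$. For $I\ne S$ the ideal
$\CI\cap H(W_I)$ is a cell ideal by induction. So if it contains one $C_x$, it
contains those of the whole two-sided cell of $x$ in $W_I$. Let $E\in\CF_c$, and
take $I$, $c'$ and $E'$ as in Lemma \ref{lem:cusp}. By Lemma \ref{lem:wI} and the
preceding remark, $C_x\in\CI$ for all $x\in c'$. Thus $E'\in\Sigma_\forall$ and
$E\in\Sigma$. This proves \eqref{eq:claim}.

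It follows by induction on $c$ that $H_{\le c}$ is a $p$-ideal. Indeed,
$(H_{\le c})^p$ contains $H_{<c}$ by induction, and contains it strictly by Lemma
\ref{lem:cc}.

Conversely, let $\CI$ be a $p$-ideal, $\pC_w\in\CI$, and $x\lrl w$ with $x\in c$.
Then $\CI$ contains a nonnegative combination $h$ of the $C_y$ which involves
$C_x$. Since $C_xC_{x^{-1}}\notin H_{<c}$, the element $hC_{x^{-1}}$ of
$\CI\cap H_{\le c}$ does not lie in $H_{<c}$. Applying \eqref{eq:claim} to
$(\CI\cap H_{\le c})+H_{<c}$, we obtain $\pC_x\in\CI$. So $\CI$ is a sum of
ideals $H_{\le c}$, and Theorem \ref{thm:finite} is proved.

\section{Affine Hecke algebras and equivariant $K$-groups}\label{sec:affine}

Let $G$ be as in the introduction, with maximal torus $T$, Weyl group $W$, root
lattice $Q$ and character lattice $P$. Put $W_a=W\ltimes Q$ and
$\tilde W_a=W\ltimes P$, and let $S_a$ be the set of simple reflections of $W_a$.
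The $p$-canonical basis of $H=H(\tilde W_a)$ is defined by the affine flag
variety of the Langlands dual group. Let $\CB$ be the flag variety of $G$,
$\CB_e$ the Springer fiber of $e\in\CN$, and
$Z=\{(e,x,y)\mid e\in\CN,\ x,y\in\CB_e\}$. For a $G$-stable subset $V\subset\CN$
let $Z_V$ be its inverse image in $Z$. If $V$ is closed, $K_V$ is the image of
$K^{G\times\BC^*}(Z_V)$ in $K^{G\times\BC^*}(Z)$.

Let $c_O$ be the two-sided cell attached to a nilpotent orbit $O$, so that
$O_w=O$ for $w\in c_O$. We have $a(c_O)=\dim\CB_e$ for $e\in O$
(\cite[4.8]{L4}), and the $a$-function restricts to that of each finite parabolic
subgroup $W_I$ (\cite{L2}). The results recalled in the introduction say that
\begin{equation}\label{eq:zero}
\Phi(H_{\le c_O})=K_{\overline O}.
\end{equation}

\begin{theorem}\label{thm:main}
Let $p$ be good for $G$. Every cell ideal of $H(\tilde W_a)$ is a $p$-ideal.
Consequently, for every closed $G$-stable subset $V$ of $\CN$, the elements
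$\Phi(\pC_w)$ with $O_w\subset V$ form a $\BZ[v^{\pm1}]$-basis of $K_V$.
\end{theorem}

The second assertion follows from the first by \eqref{eq:zero} and Lemma
\ref{lem:p}. The first says that $m_{y,w}\ne0$ implies $y\lrl w$. This is not
affected by a central torus and is compatible with products. So we assume from
now on that $G$ is simple and simply connected.

Let $L\supset T$ be a connected reductive subgroup with Weyl group $W_L$, and let
$s$ be an element of its center $Z(L)$, viewed as a character of $Q$. For a
$W_L$-module $\sigma$ put
\[
N_L(s,\sigma)=\Ind_{W_L\ltimes Q}^{W_a}(s\otimes\sigma).
\]
For a nilpotent $e\in{\rm Lie}\,L$ and an irreducible representation $\rho$ of
$\pi_0(Z_L(e))$, let $\sigma_{e,\rho}$ be the $\rho$-multiplicity space in the
total cohomology of the Springer fiber of $e$ in $L$. We consider only those
$\rho$ for which it is nonzero. Its top degree part is the Springer
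representation $E_{e,\rho}$, normalized to be trivial for regular $e$. Its other
constituents belong to larger orbits. Put
$N(s,e,\rho)=N_{G_s}(s,\sigma_{e,\rho})$, where $G_s=Z_G(s)$. We will use two
facts.
\begin{itemize}
\item[(N1)] The restriction of $N_L(s,\sigma)$ to a finite subgroup depends only
on the connected component of $Z(L)$ containing $s$, because representations of
finite groups are rigid.
\item[(N2)] If $L'$ is a Levi subgroup of $L$, then
$\Ind_{W_{L'}}^{W_L}\sigma_{e,\rho'}$ is a sum of modules $\sigma_{e,\rho}$ with
the same $e$ (the induction theorem; see \cite[\S3]{R}).
\end{itemize}

Specialize $v$ to a transcendental real number $>1$ and put $H^\BC=\BC\otimes H$.
The triples $(s,e,\rho)$ also parametrize the standard $H^\BC$-modules
$M(s,e,\rho)$ and their simple quotients $L(s,e,\rho)$, which exhaust the simple
modules (\cite{KL2}, in the normalization of \cite{L4}). The following is known.
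\begin{itemize}
\item[(M1)] $K_V$ kills $M(s,e,\rho)$ if $e\notin V$ (\cite[2.2]{X}). The
composition factors of $M(s,e,\rho)$ other than its simple quotient belong to
orbits strictly larger than that of $e$ (\cite{KL2}, \cite[\S8.6]{CG}).
\item[(M2)] Every simple quotient of the left module
$\BC\otimes K^{G\times\BC^*}(Z_O)$ is of the form $L(s,e,\rho)$ with $e\in O$
(\cite[Corollary 5.9]{KL2}; see \cite[\S4]{TX}).
\item[(M3)] For $I\subsetneq S_a$, the restriction of $M(s,e,\rho)$ to $H(W_I)$
corresponds under \eqref{eq:spec} to the restriction of $N(s,e,\rho)$ to $W_I$.
This is obtained by letting $v$ tend to $1$ (\cite{Ka,R}).
\end{itemize}

\begin{lemma}\label{lem:ineq}
Let $I\subsetneq S_a$, and let $E\in\Irr W_I$ occur in $N(s,e,\rho)$, where
$e\in O$. Then $a(E)\le\dim\CB_e$. If equality holds, then $c(E)\subset c_O$, and
$C_x$ acts nontrivially on $L(s,e,\rho)$ for some $x\in c(E)$.
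\end{lemma}
\begin{proof}
By (M3), $E$ occurs in a composition factor $L(s',e',\rho')$ of $M(s,e,\rho)$.
Some $C_x$ with $x\in c(E)$ acts nontrivially on this factor. By (M1) and
\eqref{eq:zero} we have $O\subset\overline{Ge'}\subset\overline{O_x}$. Hence
$a(E)=a(x)\le\dim\CB_e$. If equality holds, the three orbits coincide, and the
factor is $L(s,e,\rho)$.
\end{proof}

The second key result says that this bound is always attained.

\begin{theorem}\label{thm:key}
For every $(s,e,\rho)$ there are $I\subsetneq S_a$ and $E\in\Irr W_I$ such that
$E$ occurs in $N(s,e,\rho)$ and $a(E)=\dim\CB_e$.
\end{theorem}

Granting this, we prove Theorem \ref{thm:main}. The passage through a simple
quotient is taken from \cite[\S4]{TX}. Let $\CI=H_{\le c_O}$ and suppose that
$\CI^p\ne\CI$. Since $H^\BC$ is noetherian, the nonzero left module
$\BC\otimes(\CI/\CI^p)$ has a simple quotient $L$. It is killed by $\CI^p$,
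because $\CI^p$ is a two-sided ideal.

Filter $\CI$ by the ideals $K_V$ with $V\subset\overline O$. Over $\BC$ the
successive quotients are the groups $K^{G\times\BC^*}(Z_{O'})$
(\cite[5.3]{KL2}). So (M2) gives $L=L(s,e,\rho)$ with $e\in\overline O$. By
Theorem \ref{thm:key} and Lemma \ref{lem:ineq} there is a two-sided cell $c'$ of
some $W_I$ such that $H(W_I)_{\le c'}$ lies in $\CI$ and acts nontrivially on
$L$. The prime $p$ is good for the root system of $W_I$. By Theorem
\ref{thm:finite}, $H(W_I)_{\le c'}$ is spanned by $p$-canonical basis elements,
so it lies in $\CI^p$. This is a contradiction, and Theorem \ref{thm:main} is
proved.

\begin{remark}\label{rem:bad}
{\rm Let $W$ be of type $B_3$, with $s_1s_2$ of order $4$ and $s_2s_3$ of order
$3$. Put $y=s_2s_3s_2$ and $w=ys_1s_2s_3$. For one of the two Cartan matrices,
${}^2C_w$ involves $C_y$ (see the tables in \cite[\S5]{JW}). But $a(y)=3$ and
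$a(w)=4$. So Theorem \ref{thm:main} fails at $p=2$ for one of $Sp_6$ and
$Spin_7$. We have not determined all pairs $(G,p)$ with $p$ bad for which it
fails.}
\end{remark}

Let $\mathbf G$ be the group with the same root datum as $G$ over an
algebraically closed field of characteristic $p$ greater than the Coxeter number.
We identify its nilpotent orbits with those of $G$. Let $\mathbf G_1$ be its
Frobenius kernel and $T(\lambda)$ its indecomposable tilting module of highest
weight $\lambda$. The group $\tilde W_a$ acts on weights by the $p$-dilated dot
action.

\begin{corollary}[Humphreys' conjecture]\label{cor:H}
If $w\in W_a$ is minimal in $Ww$, the $\mathbf G_1$-support variety of
$T(w\cdot0)$ is $\overline{O_w}$.
\end{corollary}
\begin{proof}
The support variety contains $\overline{O_w}$ by \cite{AHR}. It is the support of
$H^\bullet(\mathbf G_1,T(w\cdot0)^*\otimes T(w\cdot0))$, and this tensor product
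is a sum of modules $T(\lambda)$. By Achar-Hardesty \cite{AH},
$H^\bullet(\mathbf G_1,T(\lambda))$ vanishes unless $\lambda=y\cdot0$ with
$y\in\tilde W_a$ minimal in $WyW$, and then its support is $\overline{O_y}$. By
\cite[\S7]{AHR} and the tilting character formula \cite{AMRW}, any $y$ which
occurs is below $w$ in the right $p$-cell preorder. Theorem \ref{thm:main} then
gives $O_y\subset\overline{O_w}$.
\end{proof}

\section{The case of classical groups}\label{sec:classical}

We prove Theorem \ref{thm:key} for classical $G$. By (N1) and (N2) we may replace
$s$ by any element of the same component of $Z(G_s)$. In type $A$ we may thus
assume that $s$ is central, and then $E=E_{e,\rho}$ will do.

Let $G$ be $Spin_{2n+1}$, $Sp_{2n}$ or $Spin_{2n}$, and put
$(b_0,b_1)=(1,1)$, $(1,0)$ or $(0,0)$ respectively. We may assume that the
eigenvalues of $s$ on the vector representation are $\pm1$. Let $\lambda^\pm$ be
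the Jordan types of $e$ on the two eigenspaces, and put
$\lambda=\lambda^+\cup\lambda^-$. Then $E_{e,\rho}$ occurs in the restriction of
the product of two representations of hyperoctahedral groups, labelled by
bipartitions $(\alpha;\beta)$ and $(\gamma;\delta)$.

Let $D$ be the infinite dihedral group generated by $r_0:x\mapsto-x$ and
$r_1:x\mapsto1-x$. Then $W_a$ is a normal subgroup of
$\hat W=D\wr\mathfrak S_n$. Let $\hat N$ be the irreducible $\hat W$-module in
which $\alpha,\beta,\gamma,\delta$ are attached to the characters of $D$ taking
the values
\[
(1,1),\quad(-1,-1),\quad(1,-1),\quad(-1,1)
\]
on $(r_0,r_1)$. It occurs in the $\hat W$-module induced from $N(s,e,\rho)$.
Conjugation by $\hat W$ permutes the finite parabolic subgroups of $W_a$ and
preserves $a$-values. So it is enough to find $E$ in $\hat N$.

For $n=n_0+n_1$, the group
$(\langle r_0\rangle\wr\mathfrak S_{n_0})\times
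(\langle r_1\rangle\wr\mathfrak S_{n_1})$
meets $W_a$ in a finite parabolic subgroup. Its $k$-th factor is of type $B$ if
$b_k=1$ and of type $D$ if $b_k=0$. Suppose that $\alpha=\alpha^0+\alpha^1$ part
by part, and similarly for $\beta,\gamma,\delta$. By the Mackey formula and the
Littlewood-Richardson rule, $\hat N$ contains $E_0\boxtimes E_1$, where
\begin{equation}\label{eq:E01}
E_0=(\alpha^0\cup\gamma^0;\beta^0\cup\delta^0),\qquad
E_1=(\alpha^1\cup\delta^1;\beta^1\cup\gamma^1).
\end{equation}
We will choose the splitting so that $a(E_0)+a(E_1)=\dim\CB_e$. The idea of
writing one symbol as the sum of two comes from \cite{L9}.

All partitions are extended by infinitely many zeros. For a bipartition
$(\mu;\nu)$ of the $k$-th factor, let $x_1\ge x_2\ge\cdots$ be the numbers
$\mu_j-j+b_k$ and $\nu_j-j$ $(j\ge1)$ in decreasing order. Let $u^k$ be this
sequence for the empty bipartition. By \cite[4.5, 4.6]{L84},
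\begin{equation}\label{eq:a}
a(\mu;\nu)=\sum_i(i-1)(x_i-u^k_i).
\end{equation}

Call a part of an orthogonal (resp.\ symplectic) partition \emph{paired} if it is
even (resp.\ odd). Such parts come in consecutive equal pairs. Put
$\eta_i=\lceil\lambda_i/2\rceil$ for an unpaired part, and
$(\eta_i,\eta_{i+1})=(\lfloor r/2\rfloor,\lfloor r/2\rfloor+1)$ for a pair
$(r,r)$. Put $y_i(\lambda)=\eta_i-i-\epsilon$, where $\epsilon=1$ if $G$ is of
type $D$ and $\epsilon=0$ otherwise. The description of the Springer
correspondence by symbols (\cite{LIC}, \cite[13.3]{C}) gives equalities of
multisets
\begin{equation}\label{eq:spr}
\begin{split}
\{y_i(\lambda^+)\}&=\{\alpha_j-2j+b_0+b_1\}\cup\{\beta_j-2j\},\\
\{y_i(\lambda^-)\}&=\{\gamma_j-2j+b_0\}\cup\{\delta_j-2j+b_1\}.
\end{split}
\end{equation}
With $y_i=y_i(\lambda)$, the usual formula for the dimension of a centralizer
becomes
\begin{equation}\label{eq:dim}
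\dim\CB_e=\sum_i(i-1)(y_i-u^0_i-u^1_i).
\end{equation}

List the parts of $\lambda^+$ and $\lambda^-$ together in decreasing order. Among
equal positive parts, put those of $\lambda^+$ first. Take the zero parts two at
a time, alternately from $\lambda^+$ and $\lambda^-$. In the symplectic case,
precede these by a single zero from $\lambda^+$ if it has an odd number of
positive parts, and then by a single zero from $\lambda^-$ under the same
condition.

By \eqref{eq:spr}, each index $i$ in this list has a \emph{type} $\alpha$,
$\beta$, $\gamma$ or $\delta$, and corresponds to a part $l_i$ of the partition
of that name. Group the types into \emph{$0$-rows}
$\{\alpha,\gamma\},\{\beta,\delta\}$ and \emph{$1$-rows}
$\{\alpha,\delta\},\{\beta,\gamma\}$. Let $z_i^k$ be minus the number of indices
$i'\le i$ in the same $k$-row as $i$, increased by $b_k$ if this row contains
$\alpha$. Substituting \eqref{eq:spr}, we find for each of the four types that
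\begin{equation}\label{eq:split}
y_i=l_i+z_i^0+z_i^1.
\end{equation}

\begin{lemma}\label{lem:x}
There are weakly decreasing sequences of integers $x^0,x^1$ with $x^0+x^1=y$ such
that $x^k$ is strictly decreasing along each $k$-row and $x^k_i=z^k_i$ whenever
$\lambda_i=0$.
\end{lemma}
\begin{proof}
For the zero parts we have $l_i=0$, and we put $x^k_i=z^k_i$. Each pair of zeros
has types $\{\alpha,\beta\}$ or $\{\gamma,\delta\}$. In the orthogonal case $z^k$
is constant on each pair and drops by $1$ from one pair to the next. In the
symplectic case the same holds for $z^1$, while $z^0$ takes the values
$(-m,-m-1),(-m-1,-m-2),\dots$ on the pairs, for some $m$. The single zeros have
types $\beta$ and $\delta$. The last of them has $z^0=z^1=-m$, and if there are
two, the first has $z^0=-m+1$ and $z^1=-m$. So the conditions hold on the zero
parts.

Now we work backwards, dividing each step $y_i-y_{i+1}$ between $x^0$ and $x^1$.
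It suffices to arrange that $x^k$ is never constant on two consecutive steps, and
is constant on a step only if $i$ and $i+1$ lie in different $k$-rows.

If $\lambda_i>\lambda_{i+1}$, the step is at least $2$, and we let both sequences
drop. In a block of equal paired parts the steps are alternately $0$ and $2$. At
a step $2$ we let both sequences drop. At a step $0$ the types are
$\{\alpha,\beta\}$ or $\{\gamma,\delta\}$, since entries coming from the same
partition in \eqref{eq:spr} differ by at least $2$. These types lie in different
$k$-rows for both values of $k$.

In a block of equal unpaired parts all steps are $1$, and we let $x^0$ and $x^1$
drop alternately. At a step inside $\lambda^+$ or inside $\lambda^-$ the types
again lie in different $k$-rows for both $k$. At most one step passes from
$\lambda^+$ to $\lambda^-$, and there the types lie in different $k$-rows for
exactly one $k$. We choose the alternation so that this $x^k$ is constant at that
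step.
\end{proof}

Put $l^k_i=x^k_i-z^k_i$. Along each $k$-row this is weakly decreasing and
eventually zero, and $l^0_i+l^1_i=l_i$ by \eqref{eq:split}. Let $\alpha^k$ consist
of the $l^k_i$ with $i$ of type $\alpha$, and similarly for $\beta,\gamma,\delta$.
Then $x^k$ is the decreasing sequence attached to $E_k$ in \eqref{eq:E01}. By
\eqref{eq:a} and \eqref{eq:dim} we get $a(E_0)+a(E_1)=\dim\CB_e$. This proves
Theorem \ref{thm:key} for classical groups.

\section{The case of exceptional groups}\label{sec:exc}

For exceptional $G$ we reduce Theorem \ref{thm:key} to the equality of two
integers.

Let $L$ be a connected reductive group. Let $\bar R(W_L)$ be the quotient of the
complexified representation ring of $W_L$ by the span of the modules induced from
proper parabolic subgroups. It is the space of class functions on the elliptic
elements. The $\sigma_{e,\rho}$ form a basis of the representation ring, and by
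(N2) the induced subspace is graded by the orbit of $e$. So $\bar R(W_L)$ has a
basis $\{\sigma_{e,\rho}\mid(e,\rho)\in\mathcal E(L)\}$ which respects this
grading. By triangularity, the $E_{e,\rho}\otimes\sgn$ with
$(e,\rho)\in\mathcal E(L)$ also form a basis.

The orbits which occur were determined by Reeder \cite[\S3]{R}. In type $A$ only
the regular orbit occurs. A distinguished orbit occurs with all its $\rho$. In
the cases that we need, each of the other orbits which occur does so once. For
these we take $\rho$ with $a(E_{e,\rho}\otimes\sgn)$ maximal, and $\rho=1$ for
$D_4(a_1)$ in $E_6$.

Table 1 lists the orbits, each followed by the numbers
$a(E_{e,\rho}\otimes\sgn)$. These are read off from the Springer correspondence
and the families in \cite[13.2, 13.3]{C}. Here and below, $m^k$ means that $m$ is
repeated $k$ times.

{\small
\[
\begin{array}{l|l}
\multicolumn{2}{c}{\text{Table 1}}\\[2pt]\hline
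B_2&(5)\,4;\ (3,1,1)\,1\\
B_3&(7)\,9;\ (5,1,1)\,4;\ (3,3,1)\,4\\
C_3&(6)\,9;\ (4,2)\,4^2\\
B_4&(9)\,16;\ (7,1,1)\,9;\ (5,3,1)\,9,6^2\\
D_4&(7,1)\,12;\ (5,3)\,7;\ (3,3,1,1)\,3\\
D_5&(9,1)\,20;\ (7,3)\,13;\ (5,3,1,1)\,7\\
D_6&(11,1)\,30;\ (9,3)\,21;\ (7,5)\,16;\ (7,3,1,1)\,13;\\
&(5,5,1,1)\,10;\ (5,3,3,1)\,10\\
D_7&(13,1)\,42;\ (11,3)\,31;\ (9,5)\,24;\ (9,3,1,1)\,21;\\
&(7,5,1,1)\,16;\ (7,3,3,1)\,16;\ (5,5,3,1)\,12\\
D_8&(15,1)\,56;\ (13,3)\,43;\ (11,5)\,34;\ (9,7)\,29;\ (7,5,3,1)\,21,18^2;\\
&(11,3,1,1)\,31;\ (9,5,1,1)\,24;\ (9,3,3,1)\,24;\\
&(7,7,1,1)\,21;\ (5,5,3,3)\,13\\
G_2&G_2\ 6;\ G_2(a_1)\ 1^2\\
F_4&F_4\ 24;\ F_4(a_1)\ 13^2;\ F_4(a_2)\ 13,10;\ F_4(a_3)\ 4^4\\
E_6&E_6\ 36;\ E_6(a_1)\ 25;\ E_6(a_3)\ 15^2;\ D_4(a_1)\ 7\\
E_7&E_7\ 63;\ E_7(a_1)\ 46;\ E_7(a_2)\ 37;\ E_7(a_3)\ 30^2;\ E_7(a_4)\ 25,22;\\
&E_7(a_5)\ 16^3;\ E_6(a_1)\ 25;\ A_4{+}A_1\ 11\\
E_8&E_8\ 120;\ E_8(a_1)\ 91;\ E_8(a_2)\ 74;\ E_8(a_3)\ 63^2;\ E_8(a_4)\ 52^2;\\
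&E_8(b_4)\ 52,47;\ E_8(a_5)\ 42^2;\ E_8(b_5)\ 37^3;\ E_8(a_6)\ 32^3;\\
&E_8(b_6)\ 32,28^2;\ E_8(a_7)\ 16^6;\ D_7(a_1)\ 32;\\
&E_6(a_1){+}A_1\ 26;\ D_7(a_2)\ 24;\ D_5{+}A_2\ 24
\end{array}
\]}

Let $L$ run over the conjugacy classes of pseudo-Levi subgroups of $G$, that is,
of the groups $G_s$, and let $(e,\rho)$ run over $\mathcal E(L)$. Put
\[
\mathbf a=\sum_{L,e,\rho}a(E_{e,\rho}\otimes\sgn),\qquad
\mathbf b=\sum_{L,e,\rho}\dim\CB_e.
\]
The $a$-values are taken in $W_L$, while the Springer fibers are those of $G$.

\begin{proposition}\label{prop:count}
If $\mathbf a=\mathbf b$, then Theorem \ref{thm:key} holds for $G$.
\end{proposition}
\begin{proof}
Let $r$ be the number of triples $(L,e,\rho)$. Let $\CR$ be the span of the
characters of all the modules $N(s,e,\rho)$, restricted to the elements of finite
order of $W_a$.

We first construct a spanning set. By Sommers \cite{S}, the pair $(L,sZ(L)^0)$
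with $L=G_s$ is determined, up to conjugacy and the center of $G$, by the class
of $L$. So by (N1) each triple $(L,e,\rho)$ defines an element of $\CR$. Call
these elements $N_1,\dots,N_r$, and let $b_1,\dots,b_r$ be the corresponding
numbers $\dim\CB_e$. An arbitrary $\sigma_{e,\rho}$ for $G_s$ is a combination of
members of our basis and of modules induced from proper Levi subgroups $L'$ of
$G_s$, all with the same orbit. For the induced terms we can move $s$ in
$sZ(L')^0$ until its centralizer is $L'$. By induction, every $N(s,e,\rho)$ is in
$\CR$ a combination of those $N_j$ with $b_j=\dim\CB_e$.

Next we construct linear forms on $\CR$. The groups $W_I$ $(I\subsetneq S_a)$ are
the Weyl groups of the pseudo-Levi subgroups of the dual group, whose root system
is isomorphic to that of $G$. Choose one $I$ for each conjugacy class of these
subgroups. The multiplicities of the representations $E_{e,\rho}\otimes\sgn$ of
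the chosen $W_I$ are linear forms $f_1,\dots,f_r$. Their $a$-values
$a_1,\dots,a_r$ add up to $\mathbf a$.

These forms are linearly independent. Indeed, the $N(s,e,\rho)$ span the
restrictions of all characters of finite-dimensional $\tilde W_a$-modules.
Evaluations of these characters at distinct conjugacy classes are independent,
since finitely many classes stay distinct in some finite quotient of
$\tilde W_a$. The elliptic classes of the chosen $W_I$ are pairwise nonconjugate
in $\tilde W_a$. This is because an elliptic element determines $W_I$, and the
automorphisms of the root system of $W_I$ fix each elliptic class (at most one
factor is not of type $A$). Finally, modulo evaluations on parabolic subgroups of
smaller rank, the forms attached to $I$ span the evaluations at the elliptic
classes of $W_I$.

It follows that $N_1,\dots,N_r$ is a basis of $\CR$. Let $\CR_{<m}$ be the span
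of the $N_j$ with $b_j<m$. By Lemma \ref{lem:ineq}, the $f_i$ with $a_i\ge m$
vanish on $\CR_{<m}$. Hence
\[
\sharp\{i\mid a_i\ge m\}\le\sharp\{j\mid b_j\ge m\}.
\]
Summing over $m\ge1$ gives $\mathbf a\le\mathbf b$. If $\mathbf a=\mathbf b$, we
have equality for all $m$, so the $f_i$ with $a_i\ge m$ span the annihilator of
$\CR_{<m}$. A module $N(s,e,\rho)$ with $\dim\CB_e=m$ gives a nonzero combination
of the $N_j$ with $b_j=m$, which does not lie in $\CR_{<m}$. So some $f_i$ with
$a_i\ge m$ does not vanish on it, and $a_i=m$ by Lemma \ref{lem:ineq}.
\end{proof}

It remains to compute $\mathbf a$ and $\mathbf b$. The $a$-values are additive
over the simple factors of $L$, and a factor $A_k$ contributes $k(k+1)/2$. An
element $e\in{\rm Lie}\,L$ is distinguished in a Levi subgroup of $L$, which is
again a pseudo-Levi subgroup of $G$. So its $G$-orbit is found in the tables of
\cite{S}, and $\dim\CB_e$ in \cite[13.1]{C}. For each $L$ we give the numbers
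$\dim\CB_e$ in the order of Table 1.

For $G_2$ they are
\[
\emptyset\ 6;\quad A_1\ 3;\quad\tilde A_1\ 2;\quad A_1{+}\tilde A_1\ 1;\quad
A_2\ 1;\quad G_2\ 0,1^2,
\]
and $\mathbf a=\mathbf b=15$. For $F_4$ they are
\begin{gather*}
\emptyset\ 24;\ \ A_1\ 16;\ \ \tilde A_1\ 13;\ \ 2A_1\ 13;\ \
A_1{+}\tilde A_1\ 10;\ \ A_2\ 9;\ \ \tilde A_2\ 9;\ \ 2A_1{+}\tilde A_1\ 9;\\
A_2{+}\tilde A_1\ 7;\ \ \tilde A_2{+}A_1\ 6;\ \ A_3\ 6;\ \
A_2{+}\tilde A_2\ 4;\ \ A_3{+}\tilde A_1\ 4;\\
B_2\ 6,13;\ \ B_2{+}A_1\ 5,10;\ \ B_3\ 3,6,9;\ \ C_3\ 3,5^2;\\
C_3{+}A_1\ 2,4^2;\ \ B_4\ 1,3,4^3;\ \ F_4\ 0,1^2,2^2,4^4,
\end{gather*}
and $\mathbf a=\mathbf b=243$.

In type $E$ we divide the groups $L$ into three sets. The first consists of the
Levi subgroups all of whose factors are of type $A$. Here the Bala-Carter label
of $e$ is the type of $L$, and the numbers $\dim\CB_e$ are
{\small
\begin{align*}
E_6:\ &36,25,20,16,15,13,12,11,10,9,8,6,5,4;\\
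E_7:\ &63,46,37,36,31,30,28,25,22,21^3,20,18,17,16,14,13^2,12,11,10,9^2,6;\\
E_8:\ &120,91,74,64,63,56,52,47,46,43,42,39,38,36,34,31,30,29,\\
&26^2,24,23,22^2,20,19,15,14,11.
\end{align*}}
The second set consists of the non-Levi subgroups all of whose factors are of
type $A$ (Table 2), and the third of the remaining groups (Table 3). The column
$a$ gives the contribution of $L$ to $\mathbf a$. A blank means that $L$ does not
occur.

{\small
\[
\begin{array}{l|r|rrr||l|r|rrr}
\multicolumn{10}{c}{\text{Table 2}}\\[2pt]
L&a&E_6&E_7&E_8&L&a&E_6&E_7&E_8\\\hline
4A_1&4&15&30&63&2A_3{+}A_1&13&&11&26\\
5A_1&5&&25&52&A_5{+}A_1&16&3&8&21\\
A_2{+}4A_1&7&&&42&A_5{+}2A_1&17&&&18\\
A_3{+}2A_1&8&7&16&37&A_5{+}A_2&18&&7&17\\
3A_2&9&7&16&37&A_5{+}A_2{+}A_1&19&&&16\\
A_3{+}3A_1&9&&15&32&2A_4&20&&&16\\
3A_2{+}A_1&10&&&32&A_7&28&&4&13\\
A_3{+}A_2{+}2A_1&11&&&28&A_7{+}A_1&29&&&11\\
2A_3&12&&13&30&A_8&36&&&8
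\end{array}
\]}

{\footnotesize
\[
\begin{array}{l|r|l|l|l}
\multicolumn{5}{c}{\text{Table 3}}\\[2pt]
L&a&E_6&E_7&E_8\\\hline
D_4&22&6,7,15&15,16,30&36,37,63\\
D_4{+}A_1&25&&12,15,25&28,32,52\\
D_4{+}2A_1&28&&10,14,22&25,31,47\\
D_4{+}A_2&31&&&21,28,42\\
D_4{+}A_3&40&&&18,24,31\\
D_5&40&2,4,7&7,10,16&20,25,37\\
D_5{+}A_1&43&&6,9,15&16,22,32\\
D_5{+}2A_1&46&&&15,21,31\\
D_5{+}A_2&49&&&13,19,28\\
D_5{+}A_3&58&&&12,16,24\\
D_6&100&&4,6,8,10,13,14&12,15,18,25,30,31\\
D_6{+}A_1&106&&3,5,7,9,11,13&10,14,17,22,26,29\\
D_7&162&&&7,9,12,15,18,21,24\\
D_8&332&&&4,6,8,10,16^3,9,12,13,15,23\\
E_6&98&0,1,3^2,7&3,4,8^2,16&12,13,21^2,37\\
E_6{+}A_1&103&&&9,11,18^2,32\\
E_6{+}A_2&113&&&7,10,16^2,28\\
E_7&337&&0,1,2,3^2,5^2,7^3,4,11&4,6,8,10^2,14^2,17^3,13,26\\
E_7{+}A_1&349&&&3,5,7,9^2,13^2,16^3,11,24\\
E_8&1195&&&0,1,2,3^2,4^2,5^2,6^2,7^3,8^3,\\
&&&&10^3,16^6,9,11,12,13
\end{array}
\]}

Adding the contributions of the three sets, we obtain
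\[
\begin{array}{c|c|c}
&\mathbf a&\mathbf b\\\hline
E_6&80+37+160=277&190+32+55=277\\
E_7&192+122+799=1113&549+145+419=1113\\
E_8&279+271+3277=3827&1157+499+2171=3827
\end{array}
\]
So $\mathbf a=\mathbf b$ in all cases. The proof of Theorem \ref{thm:key}, and
with it that of Theorem \ref{thm:main}, is complete.

\appendix

\section{Traces of Soergel bimodules}\label{app:trace}

We keep the notation of Lemma \ref{lem:wI} and its proof. The following is an
analogue of the fact that the trivial representation of a finite group is a
summand of $X\otimes X^*$ when $\dim X$ is prime to $p$.

\begin{proposition}\label{prop:trace}
For $y\in M$ we have $d(\pC_y)\in\BZ_p$. If this number is a unit, then $C_{w_I}$
lies in every $p$-ideal which contains $\pC_y$.
\end{proposition}
\begin{proof}
Let $\mathcal G$ be the simply connected group with the given root system, and
let $\mathcal P$ be its standard parabolic subgroup of type $I$. Let $R$ be the
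equivariant cohomology of a point for a maximal torus, with coefficients in
$\BZ_p$. Put $A=R^{W_I}$ and $\Lambda=R^W$. Since $p$ is not a torsion prime, $A$
and $\Lambda$ are the equivariant cohomology rings for $\mathcal P$ and
$\mathcal G$. Moreover $R$ is free over $A$, with a basis containing $1$, and $A$
is free over $\Lambda$ (\cite{D}). Put $\mu^I=\mu_S/\mu_I$. Poincar\'e duality on
$\mathcal G/\mathcal P$ shows that the $\Lambda$-linear form
\[
\tau:A\to\Lambda,\qquad\tau(f)=\sum_{u\in W/W_I}u(f/\mu^I)
\]
makes $A$ a Frobenius algebra over $\Lambda$. The same holds for $R$.

We ignore shifts of grading. Let $B_w$ be the equivariant cohomology of the
indecomposable parity sheaf over $\BZ_p$ indexed by $w$. It is a Soergel bimodule
with character $\pC_w$, and $B_{w_I}=R\otimes_AR$. Cohomology is fully faithful
on parity complexes (\cite[\S4]{AR}). So the structure constants of $\{\pC_w\}$
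describe the indecomposable summands of tensor products of the $B_w$.

Since $y\in M$, the parity sheaf indexed by $y$ is equivariant under $\mathcal P$
on both sides (\cite{JMW,WB}). Hence $B_y=R\otimes_AX\otimes_AR$ for a graded
$A\otimes_\Lambda A$-module $X$. This module is a summand of $B_y$, so it is
projective over $A$ on both sides. The form $\tau$ identifies
$X^\vee=\Hom_\Lambda(X,\Lambda)$ with both the left and the right $A$-dual of
$X$. Coevaluation for one duality and evaluation for the other give homogeneous
bimodule maps
\[
A\to X\otimes_AX^\vee\to A.
\]
Their composite is multiplication by an element $t\in A$.

To compute $t$, extend scalars from $\Lambda$ to the fraction field $F$ of $R$.
Then $A$ becomes $\prod_{u\in W/W_I}F$, and $\tau$ has the weight
$\tau_u=1/u(\mu^I)$ on the factor $u$. The module $X$ becomes a sum of lines
indexed by pairs $(u,u')$. Such a line contributes $\tau_{u'}/\tau_u$ to the
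component $u$ of $t$. The number of lines indexed by $(1,u)$ is the coefficient
$k_u$ of $T_u$ in $\pC_y$ at $v=1$. Therefore
\[
t=\sum_{u\in W/W_I}k_u\frac{\mu^I}{u(\mu^I)}
=\sum_{u\in W/W_I}k_u\,\sgn(u)\frac{u(\mu_I)}{\mu_I}=d(\pC_y)
\]
by \eqref{eq:d}. So $d(\pC_y)$ is an element of $A$ of degree $0$, that is, of
$\BZ_p$.

If it is a unit, then $A$ is a summand of $X\otimes_AX^\vee$. Now $X^\vee$ is a
summand of $Y=\Hom_\Lambda(B_y,\Lambda)$. This is the dual of $B_y$ over $R$, and
so it is again a Soergel bimodule. Thus $B_{w_I}$ is a summand of
\[
R\otimes_AB_y\otimes_AY\otimes_AR
=B_{w_I}\otimes_RB_y\otimes_RB_{w_I}\otimes_RY\otimes_RB_{w_I}.\qedhere
\]
\end{proof}

\section{Cuspidal families}\label{app:cusp}

A family $\CF$ is cuspidal if neither $\CF$ nor $\CF\otimes\sgn$ is the bijective
image under $J$ of a family of a proper parabolic subgroup. By \cite[8.1]{L84}, a
nontrivial irreducible Weyl group has a cuspidal family exactly in the types
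$B_{k^2+k}$ $(k\ge1)$, $D_{k^2}$ $(k\ge2)$, $G_2$, $F_4$, $E_6$, $E_7$ and $E_8$.
This family is then unique.

\begin{lemma}\label{lem:cusp}
Let $\CF_c$ be such a family and let $E\in\CF_c$. There are $I\ne S$, a two-sided
cell $c'\subset c$ of $W_I$ and $E'\in\CF_{c'}$ such that $E$ occurs in $J(E')$
and one of the following holds.
\begin{itemize}
\item[(i)] $c'$ contains a parabolic element.
\item[(ii)] $c'$ meets a two-sided cell, of another proper standard parabolic
subgroup, which contains a parabolic element.
\end{itemize}
\end{lemma}
\begin{proof}
In classical types we use Lusztig's symbols (\cite[4.5, 4.6]{L84}). Families
correspond to multisets of entries. Truncated induction with the sign
representation of a factor $\mathfrak S_r$ adds $1$ to the $r$ largest entries,
in both possible ways if there is a tie.

The cuspidal family has the entries $0,1,\dots,N$, with $N=2k$ in type $B$ and
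$N=2k-1$ in type $D$. In the symbol of $E$, some entries $j$ and $j+1$ lie in
different rows. Lower all entries greater than $j$ by $1$. This gives $E'$, on a
parabolic subgroup with a factor $\mathfrak S_{N-j}$. Now apply the same lowering
operation to the multiset of entries, for each of the other pairs $(i,i+1)$ with
$i\equiv j\bmod2$. For $j$ even we reach the family of the trivial group. For $j$
odd we reach the sign representation of $B_k$ or $D_k$. So the family of $E'$
contains the truncated induction of the sign representation of a parabolic
subgroup, and (i) holds.

In exceptional types we use the tables of truncated induction
(\cite{L82,Al}; see also \cite{L23}). They show that $\CF_c$ is exhausted by the
constituents of $J(E')$, where $E'$ runs over the following families. A type in
brackets denotes the family of $W_I$ whose cell contains a parabolic element of
that type. Otherwise the family is that of the sign representation.
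\[
\begin{array}{c|c|l}
W&a(c)&W_I\\\hline
G_2&1&A_1,\ \tilde A_1\\
F_4&4&A_2{+}\tilde A_1,\ \tilde A_2{+}A_1,\ B_3\,[B_2],\ C_3\,[B_2]\\
E_6&7&2A_2{+}A_1,\ D_5\,[A_3{+}A_1]\\
E_7&11&A_4{+}A_1\\
E_8&16&A_4{+}A_3,\ E_7\,[A_5{+}A_1],\ D_7\,(*)
\end{array}
\]
All of these satisfy (i), except $(*)$. This is the family of $D_7$ whose cell
contains the cell of the representation $(1^4;1^2)$ of $D_6=D_7\cap E_7$. It is
needed only for the member of $\CF_c$ of dimension $168$. That cell of $D_6$ has
$a$-value $16$. So it also lies in the unique cell of $E_7$ with $a$-value $16$,
which is the one listed. Hence $(*)$ satisfies (ii).
\end{proof}

\end{document}
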